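# An exponential improvement to Birch's theorem, in integers and in primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an integral form of degree $d$ whose singular locus has codimension $R$. All previous versions of Birch's theorem for general forms over $\mathbb Q$ require $R>2^d$. For large $d$ we prove the Hardy–Littlewood asymptotic formula when $R\ge 1.99^d$, and its analogue in prime variables when $R\ge 1.99999^d$. For every $d\ge2$ we prove the formula in primes when $R>84d2^d$.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a form of degree $d\ge2$, and put
$$\operatorname{rk}F=n-\dim\{x\in\mathbb C^n:\nabla F(x)=0\}.$$
Thus $\operatorname{rk}F=n$ when $F$ is nonsingular.

**Integer zeros.** In 1962 Birch [B] proved the expected asymptotic formula when $\operatorname{rk}F>(d-1)2^d$. Browning and Prendiville [BP] and Diao and Wurzinger [DW1] improved the lower order terms. The best known condition is $\operatorname{rk}F\ge2^{d+1}-3$, due to Diao and Wurzinger [DW2]. Over $\mathbb F_q(t)$, Hase-Liu [HL] needs only quadratically many variables under suitable hypotheses. Over $\mathbb Q$ the growth rate $2^d$ has not been improved.

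**Prime zeros.** Cook and Magyar [CM] required $\operatorname{rk}F$ to be an exponential tower in $d$. Yamagishi [Y2, Y3] reduced this to $O(d^34^d)$, and Liu and Zhao [LZ] to about $12d(d-1)4^d$. For nonsingular forms with $d\ge4$, Diao and Yamagishi [DY] need $n\ge24d^42^d$.

We lower the base of the exponential below $2$ in both problems. Fix a box $\mathcal B$ of positive volume; all boxes have sides parallel to the axes. Let $C(a,q)$ and $C^*(a,q)$ be the means of $e(aF(x)/q)$ over $(\mathbb Z/q)^n$ and $((\mathbb Z/q)^\times)^n$. Put $I(\xi)=\int_{\mathcal B}e(\xi F(x))\,dx$ and
$$\mathfrak S=\sum_{q\ge1}\sum_{a\in(\mathbb Z/q)^\times}C(a,q),\qquad \mathfrak S^*=\sum_{q\ge1}\sum_{a\in(\mathbb Z/q)^\times}C^*(a,q),\qquad \mathfrak J=\int_{\mathbb R}I(\xi)\,d\xi .$$
Write $\Lambda(x)=\Lambda(x_1)\cdots\Lambda(x_n)$. There is an absolute constant $d_0$ for which the following theorems hold.

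**Theorem 1.** *If $d\ge d_0$ and $\operatorname{rk}F\ge1.99^d$, then for $\mathcal B\subset[-1,1]^n$,*
$$\#\{x\in\mathbb Z^n\cap P\mathcal B:F(x)=0\}=\mathfrak S\mathfrak JP^{n-d}+O(P^{n-d-1/20}).$$

**Theorem 2.** *Suppose that either*

(i) *$d\ge d_0$ and $\operatorname{rk}F\ge1.99999^d$, or*

(ii) *$d\ge2$ and $\operatorname{rk}F>84d2^d$.*

*Then for $\mathcal B\subset[0,1]^n$ and every $A>0$,*
$$\sum_{x\in P\mathcal B,\ F(x)=0}\Lambda(x)=\mathfrak S^*\mathfrak JP^{n-d}+O\big(P^{n-d}(\log P)^{-A}\big).$$
*The same holds when the sum is restricted to vectors of primes.*

In both theorems the series and the integral converge absolutely. The standard arguments [B, CM] then show that $\mathfrak J>0$ if $F$ has a nonsingular real zero in the interior of $\mathcal B$. They also show that $\mathfrak S>0$ (respectively $\mathfrak S^*>0$) if $F$ has a nonsingular zero in $\mathbb Z_p^n$ (respectively $(\mathbb Z_p^\times)^n$) for every $p$. In particular, nonsingular forms of degree $d\ge d_0$ in at least $1.99^d$ variables satisfy the Hasse principle.

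The constant $d_0$ is effective but very large, and we have not optimised the bases. Theorem 2(ii) improves the results on primes quoted above in every degree $d\ge3$.

**The method.** The dilated differencing of [DW2] can be stopped after $d-\sigma$ steps, provided the frequency avoids a set of measure about $P^{2\sigma-d}$. On that set we therefore need to save only about $P^{2\sigma}$. The obstacle is a frequency $a/q$ where $q$ has a prime factor much larger than $P$. No dilation removes such a factor, and Weyl differencing costs $2^d$.

Our main new tool (§3) differences along solutions of a multidimensional Prouhet–Tarry–Escott system. It removes $L/2$ degrees at a cost of $2^{0.483L}$ instead of $2^{L/2}$. Degenerate solutions limit the saving to about $P^{0.03L}$, which is enough when $\sigma=d/100$. The idea is inspired by Vinogradov's method, but a dimension count replaces the mean value theorem.

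A second tool (§4) is a Bézout-type bound for polynomial inequalities modulo one. It treats powerful moduli and the real place, and it handles Type II sums without doubling the degree.

## 2. Preliminaries

Throughout, $P$ is large and $\mathcal L=\log P$. Implied constants and exponents $C$ may depend on $d$, on $\varepsilon$, on the numbers of variables, and on forms described as *fixed*. They do not depend on $P$, on frequencies, on primes $p$, or on the coefficients of other polynomials. "Bounded" has the same meaning. "Large $d$" means larger than an absolute constant.

We write $|x|$ for the sup norm, $\|\cdot\|$ for the distance to $\mathbb Z$, and $u\circ v=(u_\nu v_\nu)_\nu$. The symbols $\mathbb E$ and $\Pr$ refer to uniformly chosen integer vectors. Derivatives act on $v=(v_1,\dots,v_n)$: we put $\partial_\nu=\partial/\partial v_\nu$, and $\partial_g=g\cdot\nabla_v$ for a vector $g$.

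All polynomials have bounded degree. Hence a polynomial that is $O(Y)$ on $[-V,V]^n$ has derivatives of order $c$ that are $O(YV^{-c})$ on any bounded dilate of this cube.

### Geometry

We work over $\mathbb Q$ or $\mathbb F_p$ and take dimensions over the algebraic closure. The following facts are standard.

**(G1)** A variety in $\mathbb A^N$ of codimension at least $R$, defined in bounded degree, contains $O(|A|^{N-R})$ points of any finite grid $A^N$.

**(G2)** Codimensions of cones are subadditive under intersection. In particular, the codimension of a cone does not increase on restriction to a linear subspace. The zero set of polynomials of degree at most $D$ has dimension at most that of the zero set of their degree $D$ parts.

**(G3)** Suppose that polynomials $G_\nu(z;x)$, homogeneous of positive degree in $x$, define a variety of codimension at least $R$. Then the $z$ whose fibre has codimension at most $c$ form a variety of codimension at least $R-c$, defined in bounded degree. This follows from semicontinuity of fibre dimension in the universal family of forms over $\mathbb Z$.

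For a bihomogeneous form $\mathcal F(u;v)$, let $\operatorname{rk}\mathcal F$ be the codimension of $\{\nabla_v\mathcal F=0\}$ in $(u,v)$-space. By (G2), rank is subadditive. Setting $c$ of the $v$-variables to zero does not increase it, and lowers it by at most $2c$. A fixed integral form keeps its rank modulo all large primes.

**Lemma 3.** (a) *Let $\mathcal F$ have degree $d$ in $v$, in characteristic $0$ or greater than $d$. Let $\mu\neq0$ be a form of degree $l\ge0$ in $k$ variables, and let $l+i\le d-1$. Then the forms*
$$\partial_\nu\partial_{g_1}\cdots\partial_{g_i}\,\mu(\partial_{y_1},\dots,\partial_{y_k})\mathcal F(u;v)\qquad(1\le\nu\le n)$$
*define a variety of codimension at least $\operatorname{rk}\mathcal F$ in $(g,y,u,v)$-space.*

(b) (cf. [Y1]) *The form $F(u\circ v)-F(u'\circ v)$ in $((u,u');v)$ has rank at least $\frac12\operatorname{rk}F$.*

*Proof.* (a) Choose $c$ with $\mu(c)\ne0$, and restrict to $g_\iota=v$, $y_a=c_av$. By Euler's identity the forms become a nonzero multiple of $\nabla_v\mathcal F$. Apply (G2).

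(b) Restrict to $u'=0$, $u=v$, and apply the finite map $x=v\circ v$. The equations become $x_\nu\partial_\nu F(x)=0$ for all $\nu$. The solutions with exactly $c$ zero coordinates have codimension at least $c+\max(0,\operatorname{rk}F-2c)\ge\frac12\operatorname{rk}F$. ∎

### Exponential sums

For a real polynomial $\psi(v)$ put
$$\mathcal S_V(\psi)=V^{-n}\max_{\mathcal B'}\Big|\sum_{v\in\mathcal B'}e(\psi(v))\Big|,$$
the maximum being over boxes $\mathcal B'\subset[-V,V]^n$. We use five known estimates.

**(S1)** If the polynomial $\theta$ is $O(1)$ on $[-V,V]^n$, then $\mathcal S_V(\psi+\theta)\ll\mathcal S_V(\psi)$, by partial summation.

**(S2)** If $r\in\mathbb N$, $W\ge1$ and $rW\le V$, then averaging over shifts gives
$$\mathcal S_V(\psi)\ll\mathbb E_{|v^0|\le2V}\,\mathcal S_W\big(w\mapsto\psi(v^0+rw)\big).$$

**(S3)** (Weyl differencing and shrinking; see the proofs of [B, Lemmas 2.1–2.4].) If $\deg\psi\le D$, $D\ge2$ and $1\le H\le V$, then
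$$\mathcal S_V(\psi)^{2^{D-1}}\ll(\log2V)^n\Pr_{|g|\le H}\Big[\|\partial_\nu\partial_{g_1}\cdots\partial_{g_{D-1}}\psi\|\le H^{D-1}V^{-D}\text{ for all }\nu\Big].$$

**(S4)** (Dilated differencing [DW2, §2].) Let $H\ge1$, $TH\le V$ and $m=m_1\cdots m_i$ with $1\le m_\iota\le T$. Put $\Delta_h\psi(v)=\psi(v+h)-\psi(v)$ and $\psi_g=m^{-1}\Delta_{m_1g_1}\cdots\Delta_{m_ig_i}\psi$. Then $i$ applications of van der Corput's inequality give
$$\mathcal S_V(\psi)^{2^i}\ll\mathbb E_{|g|\le H}\,\mathcal S_V(m\psi_g).$$
The map $\psi\mapsto\psi_g$ is linear and preserves integrality of coefficients. It lowers degrees by at least $i$, and acts on the top degree part as $\partial_{g_1}\cdots\partial_{g_i}$. If $\psi\ll Y$ on $[-V,V]^n$, then $\psi_g\ll YT^{-i}$ there.

**(S5)** Let $r\le V$ be squarefree and $(a,r)=1$. Let $\Psi\in\mathbb Z[v]$ have degree at most $D$, where $D\ge2$, and let $\rho_p$ be the rank modulo $p$ of its degree $D$ part. Then
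$$\mathcal S_V(a\Psi/r)\ll r^\varepsilon\prod_{p\mid r}p^{-\rho_p/2}.$$
This follows by completing the sum and applying Deligne's bound [D, Théorème 8.4] on the cosets of a $\rho_p$-dimensional subspace where the top form is nonsingular. Compare [DW2, §2].

## 3. Prouhet–Tarry–Escott differencing

Let $d$ be large and $\lfloor d/2\rfloor\le L\le d$. Put
$$j=\lfloor L/2\rfloor,\quad k=\lfloor0.139L\rfloor,\quad k'=\lfloor L/10\rfloor,\quad s=j\binom{k+j}{j},\quad \frac1\kappa=\frac1k+\frac1{k-k'} .$$
By Stirling's formula, $L^{-1}\log_2s\to0.48284\ldots$ and $L^{-1}\log_2\binom{k'+L}{k'+1}\to0.48344\ldots$. Also $\kappa/L\to0.03045\ldots$. Hence
$$s\le2^{0.483L},\qquad 2s(k+1)<\binom{k'+L}{k'+1},\qquad \kappa\ge0.03L+1. \tag{3.1}$$

Let $\mathbf h=(h_1,\dots,h_{2s})$ with $h_\iota\in\{1,\dots,T\}^k$. Put $\epsilon_\iota=1$ for $\iota\le s$ and $\epsilon_\iota=-1$ for $\iota>s$.

**Lemma 4.** *Let $K=\mathbb Q$, or $K=\mathbb F_p$ with $p>T$. The proportion of $\mathbf h$ satisfying*
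$$\sum_\iota\epsilon_\iota\phi(h_\iota)=0\quad\text{for every polynomial }\phi\text{ over }K\text{ of degree at most }L\tag{3.2}$$
*is $O(T^{-2s\kappa})$.*

*Proof.* Let $\mathcal I_\iota$ be the space of polynomials of degree at most $L-1$ that vanish, with their first derivatives, at $h_1,\dots,h_{\iota-1}$. Let $Z_\iota$ be its zero set. Call $\iota$ *free* if $h_\iota\notin Z_\iota$. Fix the set of free indices, and let $a$ be its size. We bound the proportion in two ways.

First, $\mathcal I_\iota$ has codimension at most $2s(k+1)$. If $\dim Z_\iota>k'$, then some $k'+1$ coordinates are algebraically independent on $Z_\iota$. This would make the codimension at least $\binom{k'+L}{k'+1}$, contrary to (3.1). So by (G1), each non-free $h_\iota$ has $O(T^{k'})$ possible values once its predecessors are known. The proportion is therefore $O(T^{-(k-k')(2s-a)})$.

Second, fix the non-free points and regard (3.2) as a system in the free points. We claim that its Jacobian is injective at each solution being counted. Otherwise there are vectors $\xi_\iota$, not all zero, with
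$$\sum_{\iota\text{ free}}\epsilon_\iota\,\xi_\iota\cdot\nabla\phi(h_\iota)=0\qquad\text{whenever }\deg\phi\le L.$$
Take the last $\iota$ with $\xi_\iota\ne0$. Choose $\phi_0\in\mathcal I_\iota$ with $\phi_0(h_\iota)\ne0$, and an affine linear $\ell$ with $\ell(h_\iota)=0$ and $\xi_\iota\cdot\nabla\ell\ne0$. For $\phi=\phi_0\ell$ the sum has exactly one nonzero term, a contradiction.

These solutions are therefore isolated, and by Bézout's theorem there are $O(1)$ of them. The proportion is thus also $O(T^{-ka})$. Finally, $\max\{ka,(k-k')(2s-a)\}\ge2s\kappa$. ∎

For $y=(y_1,\dots,y_k)\in(\mathbb Z^n)^k$ and $h\in\mathbb Z^k$, let $h\cdot y\in\mathbb Z^n$ be the linear combination of the $y_a$ with coefficients $h$. Define forms $\mu_l$ in $k$ variables, and an operator, by
$$\mu_l(\xi)=\sum_\iota\epsilon_\iota(h_\iota\cdot\xi)^l,\qquad \Delta_{\mathbf h,y}\psi(v)=\sum_\iota\epsilon_\iota\psi(v+h_\iota\cdot y)=\sum_{l\ge1}\frac{\mu_l(\partial_y)}{l!}\psi(v).$$
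Let $q_1$ be either $0$ or an integer greater than $1$ whose prime factors all exceed $T$. Call $\mathbf h$ *good of order $l$* if $j<l\le L$ and $l$ is the least index with $\mu_l\not\equiv0\pmod{q_1}$.

**Proposition 5.** *Let $R\ge2^{0.992d}$, $d\le T\le H^{d^2}$ and $TH\le V$. Let $(\psi_u)$ be a finite family of real polynomials such that*
$$\Big(\mathbb E_u\mathbb E_{|y|\le H}\,\mathcal S_{dV}(\Delta_{\mathbf h,y}\psi_u)\Big)^{2^{d-j}}\ll\mathcal L^nH^{-R}\tag{3.3}$$
*for every good $\mathbf h$. Then $\mathbb E_u\mathcal S_V(\psi_u)\ll\mathcal L^nT^{-0.03L}$.*

*Proof.* Let $f=1_{\mathcal B'}\,e(\psi_u)$ for a box $\mathcal B'\subset[-V,V]^n$, and let $|y|\le H$. We have $\sum_vf(v)=\sum_v\mathbb E_hf(v+h\cdot y)$, and only $|v|\le dV$ contribute. Hölder's inequality gives
$$\Big|V^{-n}\sum_vf(v)\Big|^{2s}\ll V^{-n}\sum_v\Big|\mathbb E_{h_1,\dots,h_s}\prod_{\iota\le s}f(v+h_\iota\cdot y)\Big|^2 .$$
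Classify $(h_1,\dots,h_s)$ by the values of $\sum_{\iota\le s}\phi(h_\iota)$ for all monomials $\phi$ of degree at most $j$. There are $O(T^{j\binom{k+j}{j}})=O(T^s)$ classes. Apply Cauchy's inequality over the classes, expand the square, and sum over $v$. An intersection of boxes is a box, so
$$\mathcal S_V(\psi_u)^{2s}\ll T^s\,\mathbb E_{\mathbf h}\,1_{\mu_1=\dots=\mu_j=0}\;\mathcal S_{dV}(\Delta_{\mathbf h,y}\psi_u).$$

Now average over $u$ and $y$. A tuple that occurs here and is not good satisfies (3.2), over $\mathbb Q$ if $q_1=0$, and otherwise over $\mathbb F_p$ for a chosen prime $p\mid q_1$. Lemma 4 and (3.3) give
$$\mathbb E_u\mathcal S_V(\psi_u)\ll T^{1/2-\kappa}+\mathcal L^nT^{1/2}H^{-R/(2s\cdot2^{d-j})}.$$
By (3.1), $R/(2s\cdot2^{d-j})\ge2^{0.017L-0.008d-2}\ge2d^3$ for large $d$. The result follows. ∎

## 4. A Bézout bound modulo one

The next proof is in the spirit of the determinant method of Bombieri and Pila, and of Coppersmith's method for small roots of congruences.

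**Lemma 6.** *Let $G_1,\dots,G_n\in\mathbb Z[z,x]$ be homogeneous of degree $D\ge0$ in $x$, and suppose they define a variety of codimension at least $R$. Suppose $|G_\nu|\le A$ for $|z|,|x|\le H$, where $A,H\ge1$. Let $\psi_\nu(z;x)$ be real polynomials of degree less than $D$ in $x$. Suppose that $\eta>0$ and*
$$\|m\gamma\|\ge\eta H\qquad(1\le m\le AH).$$
*Then*
$$\Pr_{|z|,|x|\le H}\big[\|\gamma G_\nu+\psi_\nu\|\le\eta\text{ for all }\nu\big]\ll H^{-R}.$$
*The constant depends only on the degrees and on the numbers of variables and polynomials.*

*Proof.* We may assume $H\ge4$. If $D=0$, then $\psi_\nu=0$, the inequalities force $G_\nu=0$, and (G1) applies.

Let $D\ge1$, and let $x$ have $N$ coordinates. By (G3) and (G1), it suffices to fix $z$ with fibre of codimension $c$ and to show that there are $O(H^{N-c})$ solutions $x$.

Choose linear forms $\ell_1,\dots,\ell_{N-c}$ with bounded integer coefficients so that the $G_\nu$ and $\ell_\iota$ have only the trivial common zero. This is possible because each new form need only be nonzero on boundedly many components. By the effective Nullstellensatz, there is a bounded $D_1$ such that every form of degree at least $D_1$ lies in the ideal $(G_\nu,\ell_\iota)$. Let $E$ be the set of solutions with prescribed values of the $\ell_\iota$. It suffices to prove that $M=|E|$ is bounded.

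Let $a_1/q_1$ and $a_2/q_2$ be consecutive convergents to $\gamma$ with $q_1\le AH<q_2$. Since $\eta H\le|q_1\gamma-a_1|\le1/q_2$, we have
$$|q_r\gamma-a_r|\le(AH)^{-1},\qquad q_r\le(\eta H)^{-1}\qquad(r=1,2).$$
For $x\in E$, let $k_\nu(x)$ be an integer nearest to $\gamma G_\nu+\psi_\nu$. Define functions on $E$ by
$$w_{\nu r}=q_rk_\nu-a_rG_\nu,\qquad \omega_{\nu r}=w_{\nu r}-q_r\psi_\nu .$$
The $w_{\nu r}$ are integer valued, and $|\omega_{\nu r}|\le2/H$. Also $G_\nu=\pm(q_2w_{\nu1}-q_1w_{\nu2})$.

Give the monomial $x^{\mathbf b}w^{\mathbf a}$ the weight $|\mathbf b|_1+D|\mathbf a|_1$. Let $\mathcal W_m\subset\mathbb R^E$ be the span of the monomials of weight at most $m$. Then $\mathcal W_m=\mathbb R^E$ for large $m$.

Each $\ell_\iota$ is constant on $E$, and each $G_\nu$ is linear in $w$. So the choice of $D_1$ shows, by induction on $|\mathbf b|_1$, that $\mathcal W_m/\mathcal W_{m-1}$ is spanned by monomials of weight $m$ with $|\mathbf b|_1<D_1$. Choose a basis of each quotient from these monomials. Together they form a basis $x^{\mathbf b_\iota}w^{\mathbf a_\iota}$ $(1\le\iota\le M)$ of $\mathbb R^E$. The determinant of its values on $E$ is a nonzero integer.

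Since $\deg\psi_\nu<D$, replacing $w$ by $\omega$ changes a basis element of weight $m$ by an element of $\mathcal W_{m-1}$. This leaves the determinant unchanged. Hence
$$1\le M!\,H^{D_1M}(2/H)^{\sum_\iota|\mathbf a_\iota|_1}.$$
As $M\le H^{2N}$ and $2/H\le H^{-1/2}$, the mean of $|\mathbf a_\iota|_1$ is at most $4N+2D_1$. At least half of the distinct pairs $(\mathbf a_\iota,\mathbf b_\iota)$ therefore lie in a set of bounded size. So $M\ll1$. ∎

## 5. Reduction to admissible polynomials

Fix an integral form $\mathcal F_0(u;v)$ of bidegree $(\delta,d)$, where $\delta\in\{0,d\}$. If $\delta=0$ there are no $u$-variables.

A *scale* is a triple $(H,V,t)$ with $1\le H\le V$, with $t\ge1$ a power of $2$, and with $tVH^2\le P$. Call $\Phi\in\mathbb Z[u,v]$ *admissible* for $\mathcal F_0$ at this scale if the following hold.

- We have $\deg_u\Phi\le\delta$ and $\deg_v\Phi\le d$, and $\Phi\ll P^d$ for real $|u|\le H$, $|v|\le V$.
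- The part of $\Phi$ of bidegree $(\delta,d)$ is $t^d\mathcal F$, where $\mathcal F(u;v)=\mathcal F_0(u;b\circ v)$ for integers $1\le b_\nu\le H^2$. If $\delta=d$, all $b_\nu$ equal $1$.

Put
$$\mathcal M(\alpha\Phi)=\mathbb E_{|u|\le H}\,\mathcal S_V(\alpha\Phi(u,\cdot)),\qquad \langle b,q\rangle=\prod_\nu\gcd(b_\nu,q).$$
Note that
$$\partial_\nu\partial_{g_1}\cdots\partial_{g_i}\mathcal F(u;v)\ll H^{3d-1}\qquad(|g|,|u|,|v|\le H).\tag{5.1}$$

Call $f\in\mathbb Z[x]$ a *perturbation* of the fixed form $F$ if $\deg(f-F)<d$ and $f\ll P^d$ on $[-P,P]^n$. Define $\mathcal S^\Lambda_P$ like $\mathcal S_P$, but with the weight $\Lambda(x)$ and with boxes in $[1,P]^n$. For a set of indices $I$, let $F_I$ be $F$ with the other variables set to zero. For disjoint $I,J$ put $F_{IJ}=F_{I\cup J}-F_I-F_J$.

**Lemma 7.** *Let $f$ be a perturbation of $F$, and let $(H,V,t)$ be a scale.*

(a) *We have $\mathcal S_P(\alpha f)\ll\max\mathcal M(\alpha\Phi)$, over $\Phi$ admissible for $F$ with all $b_\nu=1$.*

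(b) *There is a finite list of pairs $(\mathcal F_0,\theta)$, depending only on $F$, with $\theta\in\{\frac14,\frac12\}$ and $\theta\operatorname{rk}\mathcal F_0\ge\frac1{12}\operatorname{rk}F$, having the following property. If $V\le P^{1/2}$ and $q\ge1$, then*
$$\mathcal S_P^\Lambda(\alpha f)\ll\mathcal L^C\tau(q)^n\max\big(\mathcal M(\alpha\Phi)/\langle b,q\rangle\big)^\theta .$$
*The maximum is over the list and over admissible $\Phi$.*

*Proof.* Part (a) is (S2) with step $t$. For (b) we use Vaughan's identity [IK, Chapter 13], in which $\mu$ is the Möbius function:
$$\Lambda=\Lambda_{\le H}+\mu_{\le H}*\log-\mu_{\le H}*\Lambda_{\le H}*1+\mu_{>H}*(\Lambda_{>H}*1).$$
Write $\log v=\int_1^P1_{v\ge\xi}\,d\xi/\xi$. In the last term, split according to whether the first factor exceeds $P^{1/2}$, and then split dyadically a factor that is at most $P^{1/2}$.

This expresses $\Lambda$ on $[1,P]$ as a superposition, of total mass $O(\mathcal L^2)$, of functions of two types. In both, $|c|,|c'|\le1$.

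- Type I: $\sum_{bv=x}c(b)1_{\mathcal I}(v)$, with $b\le H^2$ and $\mathcal I$ an interval. For $\Lambda_{\le H}$ we take $\mathcal I=\{1\}$.
- Type II: $\sum_{uv=x}c(u)c'(v)$, with $U<u\le2U$ and $H\le U\le P^{1/2}$.

Choose one such function for each coordinate, and let $I,J$ be the sets of coordinates of Types I and II. All these functions are bounded by $\tau(x)$, so they have mean square $O(\mathcal L^3)$. One of $F_I,F_J,F_{IJ}$ has rank at least $\frac13\operatorname{rk}F$.

*Suppose it is $F_I$.* Fix $x_J$ and $b$, and write $x_I=b\circ(v^0+tv)$ with $|v|\le V$, as in (S2). This is permissible because $tV\le P/b_\nu$. The resulting polynomial is admissible for $F_I$. The vector $b$ carries weight $O(\prod b_\nu^{-1})$, and $\sum_{b\le P}\gcd(b,q)/b\ll\tau(q)\mathcal L$. Since $\mathcal M\ll1$, we may take $\theta=\frac12$.

*Suppose it is $F_J$.* Fix $x_I$ and apply Cauchy's inequality to remove $c'$. This leaves an average over $u,u'$ of normalised sums over boxes of $v$ with $v_\nu\le P/U_\nu$. The phase is
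$$\alpha\big(f(x_I,u\circ v)-f(x_I,u'\circ v)\big).$$
Let $t_\nu$ be the largest power of $2$ not exceeding $\min(t,U_\nu/H)$. Then $t_\nu H\le U_\nu$ and $(t/t_\nu)V\le2P/U_\nu$; when $t_\nu=t$, the latter uses $V,U_\nu\le P^{1/2}$. Averaging over shifts, substitute
$$u_\nu=u_\nu^0+t_\nu\tilde u_\nu,\qquad u'_\nu=u_\nu^1+t_\nu\tilde u'_\nu,\qquad v_\nu=v^0_\nu+(t/t_\nu)\tilde v_\nu,$$
where $|\tilde u|,|\tilde u'|\le H$ and $|\tilde v|\le V$. The resulting polynomial is admissible for $F_J(u\circ v)-F_J(u'\circ v)$. By Lemma 3(b) we may take $\theta=\frac12$.

*Suppose it is $F_{IJ}$.* Two applications of Cauchy's inequality bound the normalised sum by
$$\mathcal L^C\mathcal S_P(\alpha f^\square)^{1/4},\qquad f^\square=f(x_I,x_J)-f(x'_I,x_J)-f(x_I,x'_J)+f(x'_I,x'_J).\tag{5.2}$$
The top form of $f^\square$ restricts to $F_{IJ}$ on $x'=0$, so its rank is at least $\operatorname{rk}F_{IJ}$. Apply (a), and take $\theta=\frac14$. ∎

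## 6. Pointwise estimates

Define the *height* of $\alpha\in\mathbb R/\mathbb Z$ by
$$Q(\alpha)=\min_{(a,q)=1}\max\big(q,\;P^d\|\alpha-a/q\|\big).$$
In this section $Q=Q(\alpha)$, the representation $\alpha=a/q+\beta$ attains the minimum, and $R=\operatorname{rk}\mathcal F_0$. We abbreviate $\mathcal M(\alpha\Phi)$ to $\mathcal M$. Each scale chosen below serves simultaneously for any finite list of forms $\mathcal F_0$.

**Proposition 8.** *Let $d$ be large, $R\ge2^{0.992d}$, $P^{1/2}\le V\le P^{0.99}$ and $Q\le V^{d/32}$. There is a scale $(H,V,t)$ at which every admissible $\Phi$ satisfies*
$$\mathcal M\ll\mathcal L^n\langle b,q\rangle\big(Q^{-20}+V^{-0.026d}\big).$$

*Proof.* Put
$$Y=\min(Q,V),\qquad H=Y^{1/d^2},\qquad T=\lfloor V/H\rfloor,\qquad i=2\lceil d/31\rceil .$$
We may assume that $Y$ exceeds any given constant, since otherwise the bound is trivial. We take $t=1$ except in Case 4. Note that $Q<T^{i/2}$.

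Call an integer *smooth* if its prime factors are at most $T$. A smooth divisor $m$ of $q$ is a product of $i$ factors, each at most $T$. Indeed, after merging factors whenever their product is at most $T$, all but at most one of them exceed $T^{1/2}$.

If $\Psi\in\mathbb Z[v]$ is $O(P^d)$ on $[-V,V]^n$, then for such $m$ we have $\beta m\Psi_g\ll Q^2T^{-i}\le1$. So (S4) and (S1) give
$$\mathcal S_V(\alpha\Psi)^{2^i}\ll\mathbb E_{|g|\le H}\,\mathcal S_V\Big(\frac a{q/m}\Psi_g\Big).\tag{6.1}$$
The same holds with $dV$ in place of $V$.

**Case 1: $q$ is not smooth.** Write $q=mq_1$, where $m$ is smooth and all prime factors of $q_1>1$ exceed $T$. Then $T\le Y=H^{d^2}$. We apply Proposition 5 with $L=\lfloor0.9d\rfloor$.

Let $\mathbf h$ be good of order $l$, and apply (6.1) to $\Psi=\Delta_{\mathbf h,y}\Phi$. Modulo $q_1$, the polynomial $\Psi_g$ has degree at most $D=d-l-i$ in $v$. Since $D\ge i/2$, we have $H^{D-1}V^{-D}<1/q_1$. Thus (S3) gives
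$$\Big(\mathbb E_{u,y}\mathcal S_{dV}(\alpha\Psi)\Big)^{2^{d-l-1}}\ll\mathcal L^n\Pr_{u,y,g}\big[\partial_\nu\partial_{g_1}\cdots\partial_{g_{d-l-1}}\mu_l(\partial_y)\Phi\equiv0\ (\mathrm{mod}\ q_1)\text{ for all }\nu\big],$$
where all variables range over $[-H,H]$.

Write $\mu_l=c\mu$ with $\mu$ primitive, and choose a prime $p$ dividing $q_1/\gcd(q_1,c)$. The congruences then hold modulo $p$ with $\mu$ in place of $\mu_l$. Since $p>T>3H^2$, no $b_\nu$ is divisible by $p$, and $\mathcal F$ has rank $R$ modulo $p$.

The top degree parts of these congruences are the forms in Lemma 3(a). By (G2) and (G1), the probability is $O(H^{-R})$. This verifies (3.3), and so
$$\mathcal M\ll\mathcal L^nT^{-0.03L}\ll\mathcal L^nV^{-0.026d}.$$

In the remaining cases $q$ is smooth. Since $H^{d^3}=Y^d\ge Q^{20}$ and $R\ge5d^32^{i+1}$, it suffices to prove
$$\mathcal M^{2^{i+1}}\ll\mathcal L^n\langle b,q\rangle H^{-R/5}.\tag{6.2}$$

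**Case 2: $q=Q$ and $\operatorname{rad}(q)\ge H^{1/2}$.** There is a squarefree $r\mid q$ with $H^{1/2}\le r\le Y$ that is either prime or at most $H$. Apply (6.1) to $\Phi$ with $m=q/r$, and then apply (S5). Here $\rho_p=\rho_p(g,u)$ is the rank modulo $p$ of the part of $\Phi_g$ of degree $d-i$ in $v$.

Let $c_p$ be the number of $b_\nu$ divisible by $p$. Apart from boundedly many primes, which affect only the constant, $\mathcal F$ has rank at least $R-2c_p$ modulo $p$. By Lemma 3(a), (G2) and (G3), the condition $\rho_p\le c$ confines $(g,u)$ to a variety of codimension at least $R-2c_p-c$. Hence (G1) gives
$$\mathbb E_{g,u}\,p^{-\rho_p/2}\ll\min(p,H)^{-R/2+c_p}.\tag{6.3}$$
The average is over $[-H,H]$ if $p>H$, and over all residues if $p\le H$. Using the Chinese remainder theorem when $r\le H$, we obtain $\mathcal M^{2^i}\ll r^\varepsilon\langle b,q\rangle H^{-R/4}$. This implies (6.2).

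**Case 3: $q=Q$ and $\operatorname{rad}(q)<H^{1/2}$.** The largest cube dividing $q$ is at least $q/H$. So there is an $r$ with $r^3\mid q$ and $Y^{1/4}\le r\le Y^{1/4}H$.

Apply (6.1) with $m=q/r^3$, and then (S2) with step $r$ and $W=V/r$. Modulo $1$, the phase $ar^{-3}\Phi_g(u,v^0+rw)$ is quadratic in $w$. By (S3) with $D=2$,
$$\mathcal M^{2^{i+1}}\ll\mathcal L^n\Pr_{u,g,v^0}\big[\|\gamma_0\,\partial_\nu\partial_{g_{i+1}}\Phi_g(u,v^0)\|\le HW^{-2}\text{ for all }\nu\big],\tag{6.4}$$
where $\gamma_0=a/r$.

Write $v^0=v^1+v'$ with $|v'|\le H$, and fix $v^1$. Apply Lemma 6 with
$$z=(g_1,\dots,g_{i+1}),\qquad x=(u,v'),\qquad G_\nu=\partial_\nu\partial_{g_1}\cdots\partial_{g_{i+1}}\mathcal F(u;v'),\tag{6.5}$$
and with $\gamma=a/r$ and $\eta=HW^{-2}$. The codimension is at least $R$ by Lemma 3(a). By (5.1) we may take $AH\ll H^{3d}$, so $AH<r$. Also $1/r\ge\eta H$. The probability is therefore $O(H^{-R})$, which proves (6.2).

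**Case 4: $q<Q=|\beta|P^d$.** Let $t$ be the largest power of $2$ with $tVH^2\le P$. Write $q$ as a product of $i$ factors, each at most $T$. The number $T^iY^{1/2}/Q$ lies between $q$ and $T^i$. By repeatedly doubling factors, we obtain a multiple $m=m_1\cdots m_i$ of $q$ with $m_\iota\le T$ and $m\asymp T^iY^{1/2}/Q$.

After (S4), the phase modulo $1$ is $\beta m\Phi_g$, which is $O(Y^{1/2})$. Apply (S2) with step $1$ and $W=VY^{-1/6}$. The terms of degree at least $3$ in $w$ are $O(1)$, and (S1) removes them. So (6.4) holds with $\gamma_0=\beta m$.

Now write $v^0=v^1+Tv'$ with $|v'|\le H$. Apply Lemma 6 with the data (6.5) and
$$\gamma=\beta mt^dT^{d-i-2},\qquad |\gamma|\asymp Y^{1/2}V^{-2}H^{2-3d},\qquad \eta=HY^{1/3}V^{-2}.$$
Since $H^{3d}=Y^{3/d}$, we have $\eta H\le|\gamma|\le1/(2AH)$. The hypothesis of Lemma 6 holds, and (6.2) follows. ∎

For primes we also need estimates at large height.

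**Lemma 9.** *Let $1\le N<Q$ and $t_0\ge1$. There is a power of two $t\le t_0$ such that*
$$\|m\alpha t^d\|\gg\min\big(N^{-2},\,Q(t_0/P)^d\big)\qquad(1\le m\le N).$$

*Proof.* We may take $t=1$ unless $\xi=\|r\alpha\|<\frac12N^{-2}$ for some $1\le r\le N$. In that case $\xi\ge rQP^{-d}$, because $r<Q$. Let $t$ be the largest power of $2$ with $t\le t_0$ and $t^d\xi\le1/(2N)$. For $1\le m\le N$,
$$r\|m\alpha t^d\|\ge\|mt^dr\alpha\|=mt^d\xi\gg\min(1/N,\;t_0^d\xi).$$
Divide by $r$. ∎

**Proposition 10.** (a) *For every $d\ge2$ there is a scale with $V=P^{1/2}$ at which every admissible $\Phi$ satisfies*
$$\mathcal M^{2^{d-1}}\ll\mathcal L^n\min(Q^{1/(3d)},P^{1/14})^{-R}.$$

(b) *Let $d$ be large, $R\ge2^{0.992d}$ and $Q>P^{d/64}$. There is a scale with $V\le P^{1/2}$ at which every admissible $\Phi$ satisfies $\mathcal M\ll P^{-d/5000}$.*

*Proof.* In both parts we choose $t$ by Lemma 9 with $t_0=P/(VH^2)$. We apply Lemma 6 with $x=u$ and $\gamma=\alpha t^d$.

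(a) Let $H=c\min(Q^{1/(3d)},P^{1/14})$ for a small constant $c>0$. We may assume $H\ge1$. Apply (S3) with $D=d$. We then need Lemma 6 for $G_\nu=\partial_\nu\partial_{g_1}\cdots\partial_{g_{d-1}}\mathcal F$, with $\eta H=H^dV^{-d}$.

By (5.1) we may take $N=AH\asymp H^{3d}$, which is less than $Q$. Lemma 9 gives
$$\|m\gamma\|\gg\min(H^{-6d},\,QV^{-d}H^{-2d})\ge c^{-3d}H^dV^{-d}\qquad(1\le m\le N).$$
For small $c$, Lemma 6 applies and gives the result.

(b) Take
$$H=P^{1/d^2},\quad V=P^{1/33},\quad T=\lfloor P^{1/68}\rfloor,\quad N=P^{d/134}.$$
Lemma 9 gives $\|m\gamma\|\gg P^{-d/67}$ for $1\le m\le N$. We use Proposition 5 with $L=\lfloor d/2\rfloor$ and $q_1=0$.

If $\mathbf h$ is good of order $l$, then $\Delta_{\mathbf h,y}\Phi$ has degree at most $D=d-l$ in $v$, and $D\ge d/2$. Apply (S3), and then Lemma 6 with $z=(y,g)$ and the integral polynomials
$$G_\nu=\partial_\nu\partial_{g_1}\cdots\partial_{g_{D-1}}\mu_l(\partial_y)\mathcal F/l!\,.$$
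The codimension is at least $R$ by Lemma 3(a). The other hypotheses hold because
$$AH\ll T^LH^{3d}\le P^{d/136+1},\qquad \eta H\le H^dV^{-d/2}\le P^{1-d/66}.$$
This verifies (3.3). Hence $\mathcal M\ll\mathcal L^nT^{-0.03L}\ll P^{-d/5000}$. ∎

## 7. Typical frequencies

The following is a two-frequency variant of the argument of Diao and Wurzinger [DW2, §§2–3].

**Proposition 11.** *Let $d$ be large, let $2\le\sigma\le d/100$ be an integer, and put $\mathfrak m=\{\alpha:Q(\alpha)>P^{3\sigma+1}\}$. There are sets $\mathfrak E(\alpha')\subset\mathbb R/\mathbb Z$, for $\alpha'\in\mathfrak m\cup\{0\}$, such that*
$$\mathfrak E(0)\cap\mathfrak m=\emptyset,\qquad \operatorname{meas}\mathfrak E(0)\ll P^{2\sigma+1-d},\qquad \operatorname{meas}\mathfrak E(\alpha')\ll P^{3\sigma+1-d},$$
*and the following holds. If $f,f'$ are perturbations of a fixed form of degree $d$ and rank $R\ge d^62^{d-\sigma}$, then*
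$$\mathcal S_P(\alpha f-\alpha'f')\ll P^{-d^3}\qquad(\alpha\notin\mathfrak E(\alpha')).$$

*Proof.* Choose a prime $p\asymp P^{1/d^2}$, and put
$$T=\lfloor P/p\rfloor,\qquad i=d-\sigma,\qquad X=T^i,\qquad N=P^d/X\ll P^{\sigma+1/d}.$$
Let $\mathcal A(\alpha')$ be the set of products $m=m_1\cdots m_i$ with $1\le m_\iota\le T$ and $\|m\alpha'\|\le1/N$. Define
$$\mathfrak E(\alpha')=\{\alpha:\|m\alpha-1/p\|>1/N\text{ for all }m\in\mathcal A(\alpha')\}.$$

If $\alpha\notin\mathfrak E(\alpha')$, apply (S4) with $H=p$ and an $m$ that witnesses this. We have $f_g,f'_g\ll N$. So (S1), (S5) and the argument for (6.3) give
$$\mathcal S_P(\alpha f-\alpha'f')^{2^i}\ll\mathbb E_g\,\mathcal S_P(f_g/p)\ll p^{\varepsilon-R/2}.$$
This proves the stated bound.

Let $0\le\chi\le1$ be a smooth function on $\mathbb R/\mathbb Z$, supported on $\|\xi\|\le1/N$, with $\hat\chi(0)\gg1/N$ and $\hat\chi(l)\ll_KN^{-1}(1+|l|/N)^{-K}$ for every $K$. We claim that
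$$\mathbb E_{m_1,\dots,m_i\le T}\,\chi(m\alpha-\xi)\gg1/N\qquad(\alpha\in\mathfrak m,\ \xi\in\mathbb R).\tag{7.1}$$

Put $Z=N^2P^{1/2}$ and let $0<|l|\le NP^{1/10}$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\le X/Z$ and $|ql\alpha-a|\le Z/X$. If $q\le Z$, then $Q(\alpha)\le N^3P^{3/5}\le P^{3\sigma+1}$, contrary to hypothesis. So $q>Z$.

Group the factors of $m$ into two halves, with ranges $X'=T^{\lfloor i/2\rfloor}\ge Z$ and $X/X'$. Vinogradov's bilinear estimate [IK, Chapter 13] and the divisor bound give
$$\mathbb E\,e(lm\alpha)\ll P^\varepsilon(1/q+1/X'+q/X)^{1/2}\ll N^{-1}P^{\varepsilon-1/4}.$$
Since $\sum_l|\hat\chi(l)|\ll1$ and larger $l$ are negligible, (7.1) follows.

Taking $\xi=1/p$ shows that $\mathfrak E(0)\cap\mathfrak m=\emptyset$. Taking $\xi=0$ and using the divisor bound gives $|\mathcal A(\alpha')|\gg P^{-\varepsilon}X/N$ for $\alpha'\in\mathfrak m$. Also $|\mathcal A(0)|\gg P^{-\varepsilon}X$.

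Finally, let $\mathcal A=\mathcal A(\alpha')$. The function $\sum_{m\in\mathcal A}\chi(m\alpha-1/p)$ vanishes on $\mathfrak E(\alpha')$ and has mean $\gg|\mathcal A|/N$. By Parseval's identity, its variance is at most
$$\sum_{l\ne0}\sum_{m\in\mathcal A}\tau(|l|m)|\hat\chi(l)|^2\ll P^\varepsilon|\mathcal A|/N.$$
Chebyshev's inequality gives $\operatorname{meas}\mathfrak E(\alpha')\ll P^\varepsilon N/|\mathcal A|$. Both measure bounds follow. ∎

## 8. Proof of the theorems

Let $S(\alpha)=P^{-n}\sum_{x\in P\mathcal B}\lambda(x)e(\alpha F(x))$, with $\lambda=1$ for Theorem 1 and $\lambda=\Lambda$ for Theorem 2. The quantity to be estimated is $P^n\int_0^1S(\alpha)\,d\alpha$. We first prove
$$S(\alpha)\ll\mathcal L^CQ(\alpha)^{-4}\qquad(Q(\alpha)\le P^{1/2}),\tag{8.1}$$
$$\int_{Q(\alpha)>Q_0}S(\alpha)\,d\alpha\ll\mathcal L^CP^{-d}(Q_0^{-1}+P^{-c})\qquad(1\le Q_0\le P^{1/2}),\tag{8.2}$$
for some $c>0$, with $c=1$ for Theorem 1.

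The set $\{Q(\alpha)\le Q\}$ has measure $O(Q^3P^{-d})$. So a term $\mathcal L^CQ(\alpha)^{-4}$ in a bound for $S(\alpha)$ contributes acceptably to (8.2).

### Minor arcs for Theorem 1

Take $\sigma=\lfloor d/100\rfloor$ and $V=P^{0.99}$. For large $d$ we have $1.99^d\ge\max(2^{0.992d},d^62^{d-\sigma})$ and $P^{3\sigma+1}\le V^{d/32}$. By Lemma 7(a) and Proposition 8,
$$S(\alpha)\ll\mathcal L^n\big(Q(\alpha)^{-20}+P^{-0.025d}\big)\qquad(\alpha\notin\mathfrak m).$$
This proves (8.1), and it applies on $\mathfrak E(0)$. The second term contributes $O(\mathcal L^nP^{2\sigma+1-1.025d})=O(P^{-d-1})$ to the integral over that set. Outside $\mathfrak E(0)$, Proposition 11 gives $S(\alpha)\ll P^{-d^3}$. This proves (8.2).

### Minor arcs for Theorem 2(ii)

Lemma 7(b) with $q=1$ and Proposition 10(a) give
$$S(\alpha)\ll\mathcal L^C\min\big(Q(\alpha)^{1/(3d)},P^{1/14}\big)^{-\operatorname{rk}F/(6\cdot2^d)}\ll\mathcal L^C\big(Q(\alpha)^{-4}+P^{-d-c}\big),$$
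because $\operatorname{rk}F/(6\cdot2^d)>14d$. Both (8.1) and (8.2) follow.

### Minor arcs for Theorem 2(i)

Take $\sigma=\lfloor d/10^5\rfloor$ and $R_0=\frac16\operatorname{rk}F$. Since $2^{1-10^{-5}}<1.99999$, for large $d$ we have $R_0\ge d^62^{d-\sigma}\ge6\cdot2^{0.992d}$.

Let $f$ be a perturbation of a fixed form of rank at least $R_0$. Apply Lemma 7(b). If $Q(\alpha)\le P^{d/64}$, Proposition 8 with $V=P^{1/2}$ gives
$$\mathcal S^\Lambda_P(\alpha f)\ll\mathcal L^C\big(Q(\alpha)^{-4}+P^{-d/400}\big).$$
Otherwise take $q=1$ in Lemma 7(b); then Proposition 10(b) gives the bound $\mathcal L^CP^{-d/20000}$. Consequently
$$\mathcal S^\Lambda_P(\alpha f)\ll\mathcal L^CQ(\alpha)^{-4}\quad(\alpha\notin\mathfrak m),\qquad \mathcal S^\Lambda_P(\alpha f)\ll\mathcal L^CP^{-5\sigma}\quad(\alpha\in\mathfrak m).\tag{8.3}$$
This proves (8.1). For (8.2) it remains to show that $\int_{\mathfrak m}S\ll\mathcal L^CP^{-d-1}$. We use Yamagishi's dichotomy [Y2] and a variant of the mean value idea of Liu and Zhao [LZ].

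Suppose first that $\operatorname{rk}F_{IJ}\ge R_0$ for some disjoint $I,J$. Fix the other variables, apply (5.2), and use Proposition 11 with $\alpha'=0$. This gives $S(\alpha)\ll\mathcal L^CP^{-d^3/4}$ on $\mathfrak m$, which suffices.

Suppose instead that $\operatorname{rk}F_{IJ}<R_0$ for all disjoint $I,J$. Choose a minimal $I_1$ with $\operatorname{rk}F_{I_1}\ge R_0$. Then $\operatorname{rk}F_{I_1}<R_0+2$, so the restriction of $F$ to the remaining variables has rank at least $4R_0-2$. Repeating this once, we obtain a partition $x=(y,z,w)$ such that the restriction of $F$ to each block has rank at least $R_0$.

For $y,z$ with coordinates in $[1,P]$, put
$$E(\alpha;y,z)=P^{-\dim w}\sum_w\Lambda(w)e(\alpha F(y,z,w)),\qquad K(y,z)=\int_{\mathfrak m}E(\alpha;y,z)\,d\alpha,$$
where $w$ runs over the corresponding factor of $P\mathcal B$. Regard $K$ as an operator between $L^2$ spaces with uniform probability measures. Then $\int_{\mathfrak m}S\ll\mathcal L^n\|K\|_{\rm op}$, and
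$$\|K\|_{\rm op}^{2d}\le\operatorname{tr}(KK^*)^d=\mathbb E\;K(y_1,z_1)\overline{K(y_2,z_1)}K(y_2,z_2)\cdots\overline{K(y_1,z_d)}.$$
Write the right side as an integral over $(\alpha_1,\dots,\alpha_{2d})\in\mathfrak m^{2d}$.

Suppose that $\alpha_{\iota+1}\notin\mathfrak E(\alpha_\iota)$ for some $\iota<2d$. The factors numbered $\iota$ and $\iota+1$ share a vector variable that occurs in no other factor. Fix all other variables, including the $w$'s. The phase in the shared variable is $\pm(\alpha_{\iota+1}f-\alpha_\iota f')$, where $f,f'$ are perturbations of a fixed form of rank at least $R_0$. By Proposition 11, the integrand is $O(\mathcal L^CP^{-d^3})$.

The remaining tuples have measure $O(P^{(3\sigma+1-d)(2d-1)})$. On them we bound each factor $E$ by $\mathcal L^CP^{-5\sigma}$, using (8.3). Taking $2d$-th roots,
$$\|K\|_{\rm op}\ll\mathcal L^C\big(P^{-d^2/2}+P^{-d+3/2-2\sigma}\big)\ll\mathcal L^CP^{-d-1}.$$
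This proves (8.2).

### Major arcs

In the prime case, read $C^*(a,q)$ for $C(a,q)$. Put $Q=\max(q,|\xi|)$. The standard approximation is
$$S(a/q+\xi P^{-d})=C(a,q)I(\xi)+\text{error}.\tag{8.4}$$
For integers the error is $O(Q^2/P)$. For primes it is $O(\exp(-c'\sqrt{\mathcal L}))$, with some $c'>0$, when $Q$ is at most a fixed power of $\mathcal L$. This is the Siegel–Walfisz theorem with partial summation.

Given $a,q,\xi$ with $Q$ large, choose $P$ so that $\mathcal L^C=Q^{1/2}$, where $C\ge1$ is as in (8.1). Then $a/q+\xi P^{-d}$ has height $Q$. Comparing (8.1) with (8.4) gives
$$C(a,q)I(\xi)\ll\max(q,|\xi|)^{-7/2}.$$
Taking $\xi=0$, and then $q=1$, shows that the singular series and singular integral converge absolutely. The part of their product with $\max(q,|\xi|)>Q_0$ is $O(Q_0^{-1/2})$.

Take $Q_0=P^{1/10}$ for Theorem 1, and $Q_0=\mathcal L^B$ with $B$ large for Theorem 2. The arcs with $q,|\xi|\le Q_0$ are disjoint and have total measure $O(Q_0^3P^{-d})$. Integrating (8.4) over them and adding (8.2) gives both asymptotic formulas.

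### Prime powers

Fixing one coordinate $x_\nu\le P$ turns $F$ into a perturbation $f$ of a fixed form of rank at least $\operatorname{rk}F-2$. We have $\int_0^1\mathcal S_P(\alpha f)\,d\alpha\ll\mathcal L^CP^{-d}$. In case (i) this follows from the minor arc argument for Theorem 1, which applies to any perturbation. In case (ii) it follows from Lemma 7(a) and Proposition 10(a).

Hence $F$ has $O(\mathcal L^CP^{n-1-d})$ zeros in $[1,P]^n$ with any given value of $x_\nu$. Zeros with a coordinate that is a proper prime power therefore contribute $O(\mathcal L^CP^{n-d-1/2})$. This completes the proof of Theorem 2. ∎
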